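# An explicit equation for the image of the Johnson homomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one explicit linear equation that cuts out the rational image of the $k$-th Johnson homomorphism of the mapping class group of $\Sigma_{g,1}$ for $g\ge k+2$. It says that a derivation is compatible with pushing a hole around the surface. Its first-order term is the Enomoto–Satoh trace. Outside the stable range, the same equation characterizes the derivations that enter the Johnson image after stabilization. Apart from $\mathrm{Sp}$-invariant vectors, one extra handle suffices in every degree. We also show that no term of the equation is redundant: each depth-$\ell$ element of the Grothendieck–Teichmüller Lie algebra gives a component of the Johnson cokernel that only $\ell$-loop traces detect.

## 1. Introduction

We work over $\mathbb Q$. Let $H=H_g=H_1(\Sigma_{g,1};\mathbb Q)$, with intersection form $\langle\,,\rangle$. Let $L(H)=\bigoplus L_m$ be the free Lie algebra, inside the tensor algebra $T(H)$. Put
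$$\mathfrak h_g(k)=\ker\big(H\otimes L_{k+1}\to L_{k+2}\big)\subset H^{\otimes(k+2)} .$$
Let $\mathfrak m_g(k)\subset\mathfrak h_g(k)$ be the rational image of the $k$-th Johnson homomorphism. For $g\ge3$, Hain [H] proved that $\mathfrak m_g=\bigoplus_k\mathfrak m_g(k)$ is the Lie subalgebra generated by $\mathfrak h_g(1)=\Lambda^3H$. A basic problem of the subject is to find equations for $\mathfrak m_g$ and to explain their meaning (see the two problems that open [MSS2]).

### Previous results

* Morita [M] found the irreducible $\mathrm{Sp}$-module $[k]$ in the cokernel for odd $k\ge3$. Enomoto and Satoh [ES] introduced a stronger obstruction $c_k$ and found the series $[1^{4m+1}]$. The map $c_k$ contracts the first two tensor factors and passes to cyclic words.
* Stably, $c_k$ detects the whole cokernel for $k\le5$, but not for $k=6$ [MSS1]. Kuno and Sato [KS] detected the rest of degree 6 with a 2-loop trace.
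* Conant [C], building on [CKV], defined $r$-loop traces that jointly detect the cokernel for $g\gg k$. Their targets are spaces of graphs modulo iterated brackets.
* The strongest general results come from Kupers–Randal-Williams [KRW], Felder–Naef–Willwacher [FNW] and Naef–Willwacher [NW]. For $g\ge3k$, [NW] gives the character of the cokernel and identifies $\mathfrak m_g(k)$ with the joint kernel of "higher Enomoto–Satoh traces". These are differentials in a spectral sequence. Each is defined on the kernel of the previous one, by solving equations in a graph complex.

These descriptions are confined to the stable range, and they do not give a closed equation in tensors. As far as I know, it was also open whether any trace beyond two loops is needed.

### The equation

Adjoin a letter $t$ to $H$. For $x\in H$, let $P_x$ be the derivation of $T(H\oplus\mathbb Qt)$ with
$$P_x(y)=\langle x,y\rangle\,t\quad(y\in H),\qquad P_x(t)=[t,x].$$
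Let $\nabla_x(q)=xq+P_x(q)$, and define a linear map $\Phi:T(H)\to T(H\oplus \mathbb Qt)$ by
$$\Phi(x_1\cdots x_m)=\nabla_{x_1}\cdots\nabla_{x_m}(1).$$
For example, $\Phi(xyz)=xyz+\langle x,y\rangle tz+\langle x,z\rangle yt+\langle y,z\rangle tx$. Let $\Phi_\ell$ be the part of degree $\ell$ in $t$, so that $\Phi_0=\mathrm{id}$. On $\mathfrak h_g(k)\subset H\otimes L_{k+1}$ put
$$\Theta_\ell=\mathrm{id}\otimes\Phi_\ell,\qquad \Theta=\sum_{\ell\ge1}\Theta_\ell=\mathrm{id}\otimes(\Phi-\mathrm{id}).$$
For $G\ge g$ we regard $\mathfrak h_g$ as a subspace of $\mathfrak h_G$. The map $\Theta$ commutes with these inclusions.

**Theorem A.** *Let $g\ge3$ and $k\ge2$.*

1. *We always have $\mathfrak m_g(k)\subset\ker\Theta$. If $g\ge k+2$, then*
$$\mathfrak m_g(k)=\{D\in\mathfrak h_g(k):(\mathrm{id}\otimes\Phi)(D)=D\}.$$
*The $[\lambda]$-isotypic parts of the two sides agree whenever $2g\ge k+4+\max(|\lambda|,2)$.*
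2. *For arbitrary $g\ge 3$ and $k\ge 2$, an element $D\in\mathfrak h_g(k)$ satisfies $\Theta(D)=0$ if and only if $D\in\mathfrak m_G(k)$ for some $G\ge g$. If $D$ has no $\mathrm{Sp}$-invariant component, in particular if $k$ is odd, one can take $G=g+1$. Otherwise one can take $G=\max(g+1,\,k/2+3)$.*

We will see that $\ker\Theta_1=\ker c_k$. The next theorem shows that all the higher terms are needed too.

A *$j$-fold contraction* is a linear combination, with coefficients independent of the genus, of maps $H^{\otimes m}\to H^{\otimes(m-2j)}$ that contract $j$ disjoint pairs of factors and permute the others. A *contraction map* is a finite matrix of such maps, with $j$ allowed to vary. Thus $\Theta_\ell$ consists of $\ell$-fold contractions.

The Grothendieck–Teichmüller Lie algebra $\mathfrak{grt}_1$ [D] is spanned by homogeneous Lie polynomials $\phi(x,y)$. The *depth* of $\phi$ is the lowest degree $\ell$ in $y$ that occurs. We write $\phi_\ell$ for the part of that degree.

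**Theorem B.** *Let $g\ge3$, and let $\phi\in\mathfrak{grt}_1$ have degree $N$ and depth $\ell$. Put $k=N+\ell-1$ and $n=N-\ell+1$. For each nonzero $x\in H$ there is an explicit $D\in\mathfrak h_g(k)$ with*
$$\Theta(D)=x\otimes\phi_\ell(x,t).$$
*Moreover:*

1. *The multiplicity of $[n]$ in $\big(\bigcap_{j\ge1,\,j\ne\ell}\ker\Theta_j\big)/\mathfrak m_g(k)$ is at least the dimension of the depth-graded piece of $\mathfrak{grt}_1$ of degree $N$ and depth $\ell$.*
2. *If $j\neq\ell$, every $j$-fold contraction that vanishes on $\mathfrak m_G(k)$ for large $G$ also vanishes on $D$.*
3. *Every depth $\ell\ge1$ occurs.*

So no family of traces of bounded loop order cuts out the Johnson image in all degrees, and no loop order can be omitted. Depth one gives Morita's components. The first example in depth two, $[\sigma_3,\sigma_5]$, gives a copy of $[7]$ in $\ker c_9/\mathfrak m_g(9)$.

### Method

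Think of $t$ as the loop around an extra hole, and of $P_x$ as pushing the hole along $x$. The formulas for $P_x$ are those of the infinitesimal surface braid Lie algebra [B]. The equation $\Theta(D)=0$ says that $D$ normalizes the Lie algebra of pushes, which makes necessity easy.

For sufficiency we turn the hole into one foot of a new handle. Pushes then become handle slides, whose leading terms generate $\mathfrak{sp}_{2g+2}$. The Bernoulli series that performs this substitution is familiar from elliptic associators [E] and from [AKKN].

Given Hain's theorem, the proof of Theorem A is elementary except for the trivial isotypic component, where we use [FNW], [NW] and [W]. Theorem B uses [AT] and [D]. We do not decide whether the extra handle in Theorem A(2) is ever necessary.

## 2. Cyclic words

We recall the formalism of Kontsevich [K] and Drinfeld [D].

Let $W$ be a finite-dimensional space with an alternating form, possibly degenerate, and a basis $e_i$. Let $V$ be obtained from $W$ by adjoining finitely many letters $t_j$, called *holes*. Elements of $W$ have weight 1 and holes have weight 2. A hat denotes completion by weight.

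For $u,v\in L(V)$, let $(u,v)$ be the class of $uv$ in the space $T(V)/[T(V),T(V)]$ of cyclic words. Let $F(V)$ be the span of these classes. Then
$$(u,v)=(v,u),\qquad ([u,w],v)=(u,[w,v]).$$

For a basis letter $z$, the cyclic derivative $\partial_zf$ is the sum, over occurrences of $z$ in $f$, of the word obtained by deleting that occurrence and reading on from the next letter. The two identities above show that $\partial_zf\in L(V)$ for $f\in F(V)$. A derivation $\delta$ of $L(V)$ acts on $F(V)$ by $\delta f=\sum_z(\delta z,\partial_zf)$.

The map $f\mapsto\sum_z z\otimes\partial_zf$ is cyclic symmetrization. It identifies $F(V)$ with the cyclically invariant tensors in $V\otimes L(V)$, that is, with the kernel of the bracket $V\otimes L(V)\to L(V)$.

Attach to $f\in F(V)$ the derivation
$$X_f(y)=\sum_i\langle e_i,y\rangle\,\partial_{e_i}f\quad(y\in W),\qquad X_f(t_j)=[t_j,\partial_{t_j}f],$$
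and set
$$\{f,h\}=X_f(h)=\sum_{i,i'}\langle e_i,e_{i'}\rangle(\partial_{e_i}f,\partial_{e_{i'}}h)+\sum_j\big(t_j,[\partial_{t_j}f,\partial_{t_j}h]\big).\tag{1}$$
This is a Lie bracket of weight $-2$. Indeed, cyclic words are separated by traces of matrices, and on matrices (1) is the product of a constant Poisson structure and Lie–Poisson structures.

The map $f\mapsto X_f$ is a Lie homomorphism. To see this, add a letter $\xi$ orthogonal to everything and apply the Jacobi identity, using $\{f,(\xi,z)\}=(\xi,X_fz)$.

We identify $\mathfrak h_g(k)$ with the weight $k+2$ part of $F(H)$. The weight 2 part is $\mathfrak{sp}(H)$. In this notation
$$\Theta(f)=\sum_i e_i\otimes\big(\Phi(\partial_{e_i}f)-\partial_{e_i}f\big).$$
Put $\mathfrak n_g=\mathfrak{sp}(H)\oplus\mathfrak m_g$. By Hain's theorem, this is the subalgebra of $F(H)$ generated by weights 2 and 3.

## 3. The equation as a normalizer condition

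In $F(H,t)$ we have $X_{(x,t)}=P_x$. Let $p:L(H)\to F(H,t)$ be the Lie homomorphism with $p(x)=(x,t)$. The element $(t,t)$ is central, so
$$\mathfrak p=p(L(H))+\mathbb Q\,(t,t)$$
is a graded subalgebra. We write $\equiv$ for congruence modulo $\mathfrak p$ or $\widehat{\mathfrak p}$.

**Lemma 3.1.** *For $u\in L(H)$ we have $\partial_tp(u)=\Phi(u)$, and*
$$p(u)=\sum_{\ell\ge0}\frac1{\ell+1}\,(t,\Phi_\ell u).$$

*Proof.* Extend $x\mapsto P_x$ and $x\mapsto\nabla_x$ to Lie homomorphisms on $L(H)$. Operators of the form "derivation of $L(H,t)$ plus left multiplication by a Lie element" are closed under commutators. Evaluating at 1 therefore gives
$$\nabla_u(q)=P_u(q)+\Phi(u)q,\qquad \Phi(u)\in L(H,t).$$
From the definition, $\nabla_x(tq)=t\nabla_x(q)$. Hence $\nabla_u(t)=t\Phi(u)$, that is, $P_u(t)=[t,\Phi(u)]$.

On the other hand $P_u=X_{p(u)}$, so $P_u(t)=[t,\partial_tp(u)]$. The centralizer of $t$ in the free Lie algebra is $\mathbb Qt$. This proves the first claim for homogeneous $u$ of degree other than 2. For $u=[x,y]$, both sides equal $[x,y]+2\langle x,y\rangle t$.

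Setting $t=0$ is a homomorphism for (1) and kills $p(H)$. So $p(u)$ has no term free of $t$, and Euler's identity gives the second claim. ∎

In particular, the part of $p(u)$ linear in $t$ is $(t,u)$, and this determines $u$. Suppose $u\in L_m$ with $m\ge3$, and suppose $\psi\in F(H,t)$ has weight $m+2$ and only terms of degree at least 2 in $t$. Then
$$(t,u)\equiv\psi\iff (t,u)-\psi=p(u)\iff\Phi(u)-u=-\partial_t\psi.\tag{2}$$

Let $\mathfrak s_g=\{f\in F(H):\{f,\mathfrak p\}\subset\mathfrak p\}$, and put $\mathfrak s_g(k)=\mathfrak s_g\cap\mathfrak h_g(k)$.

**Proposition 3.2.** *We have $\mathfrak n_g\subset\mathfrak s_g$, and $\mathfrak s_g(k)=\ker\Theta$ for $k\ge2$.*

*Proof.* For $f\in F(H)$ we have $\{f,(x,t)\}=(t,X_fx)$. So $f\in\mathfrak s_g$ if and only if $(t,\partial_{e_i}f)\equiv0$ for all $i$. For $k\ge2$ this means $\Theta(f)=0$, by (2). In weights 2 and 3 it always holds, by Lemma 3.1 and because $(t,t)\in\mathfrak p$. A normalizer is a subalgebra, so $\mathfrak s_g$ contains $\mathfrak n_g$. ∎

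**Proposition 3.3.** *On $\mathfrak h_g(k)$ we have $\ker\Theta_1=\ker c_k$.*

*Proof.* Let $C_i$ contract the factors in positions $i$ and $i+1$. For $w\in H^{\otimes m}$, the monomials of $\Phi_1(w)$ that begin with $t$ add up to $t\sum_{i<m}C_iw$. This follows by induction on $m$, using $\nabla_x(tq)=t\nabla_x(q)$.

A Lie element linear in $t$ is determined by its monomials that begin with $t$. Hence $\Theta_1D=0$ if and only if $\sum_{i=2}^{k+1}C_iD=0$. Since $D$ is cyclically invariant, this is the sum of the $k$ rotations of $C_1D$. It vanishes exactly when the cyclic word $c_k(D)$ does. ∎

## 4. Turning the hole into a handle

Let $a,b$ be new letters with $\langle a,b\rangle=1$, orthogonal to all others. Put
$$\mu=\frac{\mathrm{ad}_a}{1-e^{-\mathrm{ad}_a}}(b)=b+\tfrac12[a,b]+\tfrac1{12}[a,[a,b]]+\cdots .$$
Only the terms $\mathrm{ad}_a^jb$ with $j=1$ or $j$ even occur.

We have $P_aa=0$ and $P_a^j\,b=(-\mathrm{ad}_a)^{j-1}t$ for $j\geq 1$. Therefore
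$$e^{P_a}b=b+\frac{1-e^{-\mathrm{ad}_a}}{\mathrm{ad}_a}(t),\qquad e^{P_a}\mu=\mu+t.\tag{3}$$

**Lemma 4.1.** *For any $V$ as in §2, the substitution $t\mapsto\mu$ is a Lie homomorphism $F(V,t)\to\widehat F(V,a,b)$.*

*Proof.* Let $\xi,\eta$ be letters orthogonal to everything. By the chain rule and (1), it suffices to show that
$$R=\{(\xi,\mu),(\eta,\mu)\}-(\mu,[\xi,\eta])$$
vanishes. The substitution $e^{P_a}$ acts on $\widehat F(\xi,\eta,a,b,t)$ as $\exp\{(a,t),\cdot\}$, so it preserves the bracket. By (3),
$$e^{P_a}R=\{(\xi,\mu+t),(\eta,\mu+t)\}-(\mu+t,[\xi,\eta])=R.$$
But $R$ is free of $t$ and linear in $b$. So $e^{P_a}R-R$ is obtained from $R$ by replacing $b$ with $t-\frac12[a,t]+\cdots$. If $R$ were nonzero, its term of lowest weight would survive this replacement. Hence $R=0$. ∎

Now write $H_{g+1}=H_g\oplus\mathbb Qa\oplus\mathbb Qb$.

**Lemma 4.2.** *If $g\ge3$ and $x\in H_g$, then $(x,\mu)\in\widehat{\mathfrak n}_{g+1}$.*

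*Proof.* Write $\mathfrak n=\mathfrak n_{g+1}$. The terms of weights 2 and 3 lie in $\mathfrak n$. It remains to show that $(\mathrm{ad}_a^jx,b)\in\mathfrak n$ for even $j\ge2$.

We may assume $x\neq0$. Choose a symplectic basis containing pairs $(v,v^*)$ with $\langle v,v^*\rangle=1$ for $v=a,x,y,z$, where $a^*=b$. For $u\in L(a,x,y,z)$ put $E_v(u)=-(u,v^*)$. Its derivation sends $v$ to $u$ and kills the other three of these letters. The elements $E_v(u)$ bracket as the corresponding derivations of $L(a,x,y,z)$. Write $w\cdot v$ for the adjoint action of an associative polynomial $w$ on $v$.

*Step 1. If $v\ne v'$ are two of the four letters and $w$ is a word in the other two, then $E_{v'}(w\cdot v)\in\mathfrak n$.* This holds for the empty word. For a letter $c\ne v,v'$ we have
$$\{E_v([c,v]),E_{v'}(w\cdot v)\}=E_{v'}(wc\cdot v),$$
which gives the induction step.

*Step 2.* For $w\in T(a,x)$, let $\tau(w)$ be the class of $E_y(w\cdot y)$ modulo $\mathfrak n$. By Step 1, $\mathfrak n$ contains
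$$\{E_z(w\cdot y),E_y(w'\cdot z)\}=E_y(w'w\cdot y)-E_z(ww'\cdot z).$$
Comparing with the same identity for the pair $(ww',1)$ gives $\tau(ww')=\tau(w'w)$.

*Step 3. We have $\tau(w)=0$ for $w=a^{j-1}x$ with $j$ even.* By Step 1, $(z^*,w\cdot y)\in\mathfrak n$. Bracketing with $(y,z)$ gives $(y,w\cdot y)\in\mathfrak n$. Bracketing next with $(y^*,y^*)$ gives
$$(y^*,w\cdot y)+(y,w\cdot y^*)\in\mathfrak n.$$
Since $w$ has even length, the second summand equals $(y^*,xa^{j-1}\cdot y)$. By Step 2, $2\tau(w)=0$.

*Step 4.* Put $r=\mathrm{ad}_a^{j-1}x$. The derivation $E_a([a,y])$ sends $r$ to $[r,y]-\mathrm{ad}_a^{j-1}[x,y]$. Thus
$$\{E_y(r),E_a([a,y])\}=E_a(\mathrm{ad}_a^jx)-E_y(r\cdot y)+E_y(a^{j-1}x\cdot y).$$
The left side lies in $\mathfrak n$ by Step 1. We have $\tau(r)=0$ by Step 2, since $r$ is a commutator, and $\tau(a^{j-1}x)=0$ by Step 3. Hence $E_a(\mathrm{ad}_a^jx)\in\mathfrak n$, as required. ∎

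Lemmas 4.1 and 4.2 together give, for $g\ge3$,
$$p(u)\big|_{t=\mu}\in\widehat{\mathfrak n}_{g+1}\qquad\text{for all }u\in L(H_g).\tag{4}$$

**Proposition 4.3.** *Let $g\ge3$, $k\ge2$ and $f\in\mathfrak s_g(k)$. For every $G>g$, the class of $f$ in $\mathfrak h_G(k)/\mathfrak m_G(k)$ is $\mathrm{Sp}(H_G)$-invariant.*

*Proof.* Since $\mathfrak s_g(k)\subset\mathfrak s_{G-1}(k)$, we may assume $G=g+1$. Let $x\in H_g$. By (2), $(t,X_fx)=p(X_fx)$. So (4) gives $(\mu,X_fx)\in\widehat{\mathfrak n}_{g+1}$. Taking the term of lowest weight, we get
$$\{f,(x,b)\}=(b,X_fx)\in\mathfrak m_{g+1}(k).$$
The symplectic map $a\mapsto -b$, $b\mapsto a$ fixes $f$, so also $\{f,(x,a)\}\in\mathfrak m_{g+1}(k)$.

The class of $f$ is therefore killed by all $(x,a)$ and $(x,b)$. These elements generate $\mathfrak{sp}(H_{g+1})$. Indeed, their brackets include $(a,a)$ and $(b,b)$, hence $(a,b)$, and
$$\{(x,a),(y,b)\}=(x,y)+\langle x,y\rangle(a,b).\qquad∎$$

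## 5. Proof of Theorem A

### 5.1. Invariant vectors

We use the following results of [FNW], as presented in [NW, §§2–3]. Fix $k\ge2$. The weight $k$ part of the graph complex $\mathsf{GC}_{(g),1}$ is
$$C(H)=\bigoplus_{\ell\ge0}C_\ell(H),\qquad C_\ell(H)=\mathcal G_{\ell,n}\otimes_{S_n}H^{\otimes n},\qquad n=k+2-2\ell\ge0.$$
Here $\mathcal G_{\ell,n}$ is spanned by connected, at least trivalent graphs without tadpoles, of loop order $\ell$, with $n$ labelled legs. A graph with $e$ internal edges has degree $e-k+1$.

The differential is $\delta_{\rm split}+\delta_{\rm glue}$. The first term acts on $\mathcal G_{\ell,n}$ by splitting vertices. The second joins two legs using $\langle\,,\rangle$ and raises $\ell$ by one. The results are:

* **(G1)** The $\delta_{\rm split}$-cohomology of $C_0(H)$ is $\mathfrak h_g(k)$, in degree 0. For $\ell\ge1$, that of $C_\ell(H)$ vanishes in degrees $\le0$.
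* **(G2)** For $g\ge3k$, the image of $H^0(C(H))\to\mathfrak h_g(k)$ is $\mathfrak m_g(k)$.

We need one more fact.

* **(G3)** If $n=0$, the $\delta_{\rm split}$-cohomology of $C_\ell(H)$ also vanishes in degree 1.

Indeed, $\mathcal G_{\ell,0}$ is the $\ell$-loop part of Kontsevich's complex $\mathsf{GC}_2$. Our degree 1 means $e=2\ell-2$, which is degree $-2$ in its usual grading. The cohomology of $\mathsf{GC}_2$ vanishes in negative degrees [W].

**Proposition 5.1.** *For $g\ge3$ and $k\ge2$, we have $\mathfrak s_g(k)\subset\mathfrak m_G(k)$ for all large $G$.*

*Proof.* Choose $S_n$-equivariant deformation retractions $(i,\pi,h)$ of the complexes $\mathcal G_{\ell,n}$ onto their cohomology. Let $\mathcal E(H)$ be the $\delta_{\rm split}$-cohomology of $C(H)$. The homological perturbation lemma gives a differential and a quasi-isomorphism
$$d=\sum_{j\ge0}\pi\,\delta_{\rm glue}(h\delta_{\rm glue})^j\,i,\qquad \sum_{j\ge0}(h\delta_{\rm glue})^j\,i:(\mathcal E(H),d)\to C(H).$$
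The sums are finite, and both maps commute with all symplectic embeddings. The quasi-isomorphism agrees with $i$ modulo higher loop order.

Take $G\ge\max(3k,2g)$. By (G1) and (G2), the kernel of $d:\mathfrak h_G(k)\to\mathcal E^1(H_G)$ is $\mathfrak m_G(k)$. By (G3), $\mathcal E^1(H)$ embeds naturally in a sum of tensor powers $H^{\otimes n}$ with $n\ge1$.

Let $f\in\mathfrak s_g(k)$. Then $df$ lies in $\mathcal E^1(H_g)$, and it is $\mathrm{Sp}(H_G)$-invariant by Proposition 4.3. Some element of $\mathrm{Sp}(H_G)$ moves $H_g$ to a subspace meeting it in zero. As $n\geq 1$, this forces $df=0$. ∎

### 5.2. Changing the genus

Let $Q_n(H)$ be the quotient of $H^{\otimes n}$ by all tensors obtained by inserting the symplectic element $\omega$ in two positions. Every irreducible $\mathrm{Sp}(H)$-module $[\lambda]$ with $|\lambda|=n$ occurs in $Q_n(H)$ [FH, §17.3]. By semisimplicity and the first fundamental theorem of invariant theory, every equivariant map $H^{\otimes m}\to Q_n(H)$ is induced by a contraction map.

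**Lemma 5.2.** *Let $A$ be a contraction map defined on $H^{\otimes m}$, and let $\varphi:H^{\otimes m}\to H^{\otimes n}$ be another. Suppose that $\varphi$ induces the zero map $\ker A\to Q_n(H_g)$ for one genus $g$ with $2g\ge m+n$. Then $\varphi$ vanishes on $\ker A$ in every genus.*

*Proof.* By semisimplicity, the map to $Q_n(H_g)$ factors equivariantly through $A$. So there is a contraction map $\chi$ such that $\varphi-\chi A$ induces zero from $H_g^{\otimes m}$ to $Q_n(H_g)$. We show that all coefficients of $\varphi-\chi A$ vanish.

Fix one pattern of pairs and permutation, and a symplectic basis $a_i,b_i$. Form a tensor by placing $a_1,\dots,a_n$ in the uncontracted positions, in the order the pattern prescribes. Place the pairs $a_i,b_i$ with $n<i\le(m+n)/2$ in the contracted positions. The coefficient of $a_1\otimes\cdots\otimes a_n$ is a well-defined functional on $Q_n(H_g)$. On the image of our tensor it equals $\pm1$ for the chosen pattern and 0 for every other pattern.

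Hence $\varphi=\chi A$ in every genus. ∎

The subspace $\mathfrak h_g(k)\subset H^{\otimes(k+2)}$ is cut out by linear combinations of permutations [ES, §5]. So for each $k\ge1$, the space $\mathfrak s_g(k)$ is the kernel of a contraction map independent of $g$.

### 5.3. End of the proof

By Proposition 3.2, $\mathfrak m_g(k)\subset\mathfrak s_g(k)=\ker\Theta$. Put $Y_g(k)=\mathfrak s_g(k)/\mathfrak m_g(k)$, and note that $Y_g(1)=0$.

*(a) If $n=|\lambda|\ge1$ and $2g\ge k+n+4$, then $[\lambda]$ does not occur in $Y_g(k)$.*

Suppose it does. Then some contraction map $\varphi$ induces a map $H_g^{\otimes(k+2)}\to Q_n(H_g)$ with image $[\lambda]$ that kills $\mathfrak m_g(k)$ but not $\mathfrak s_g(k)$. Here $g-1\ge3$, so by Proposition 4.3 this map kills $\mathfrak s_{g-1}(k)$.

Compose it with the projection $Q_n(H_g)\to Q_n(H_{g-1})$. Since $2(g-1)\ge k+2+n$, Lemma 5.2 applies in genus $g-1$. It shows that $\varphi$ kills $\mathfrak s_g(k)$, a contradiction.

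*(b) If $2g\ge k+6$, then $Y_g(k)$ has no nonzero invariant vector.*

Let $\varphi:H^{\otimes(k+2)}\to\mathbb Q$ be a contraction map that kills $\mathfrak m_g(k)$. Then $f\otimes h\mapsto\varphi(\{f,h\})$ defines an invariant functional on $Y_g(k-1)\otimes\mathfrak h_g(1)$. We have $\mathfrak h_g(1)=[1^3]\oplus[1]$, and by (a) neither summand occurs in $Y_g(k-1)$. So the functional vanishes on $\mathfrak s_g(k-1)\otimes\mathfrak h_g(1)$.

This space is the kernel of a contraction map on $H^{\otimes(k+4)}$, and the bracket is given by a contraction map. By Lemma 5.2, $\varphi$ kills $\{\mathfrak s_G(k-1),\mathfrak h_G(1)\}$ for every $G$. In particular it kills $\mathfrak m_G(k)$. By Proposition 5.1 it kills $\mathfrak s_g(k)$, which proves (b).

*(c) If $g\ge k+2$, then $Y_g(k)=0$.*

A constituent $[\lambda]$ has $|\lambda|\le k+2$ and $|\lambda|\equiv k\pmod 2$. By (a) and (b), only $|\lambda|=k+2$ remains.

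We have $\lambda\neq(1^{k+2})$, because the Jacobi identity excludes $\Lambda^{k+1}H$ from $L_{k+1}$ when $k\ge2$. A vector of weight $\lambda$ therefore involves only $a_1,\dots,a_{k+1}$. If it lies in $\mathfrak s_g(k)$, then it lies in $\mathfrak s_{g-1}(k)$. By Proposition 4.3 its class is invariant, and hence zero.

This proves part (1).

For part (2), if $D\in\mathfrak m_G(k)$ then $\Theta(D)=0$. Conversely, the map $\mathfrak s_g(k)\to Y_G(k)$ is $\mathrm{Sp}(H_g)$-equivariant. For $G>g$ its image consists of $\mathrm{Sp}(H_G)$-invariant vectors, by Proposition 4.3. So it kills all nontrivial isotypic components already for $G=g+1$. By (b), it is zero if in addition $2G\ge k+6$. ∎

## 6. Proof of Theorem B

### 6.1. Two relations

We use Alekseev–Torossian [AT, Theorem 4.1 and Proposition 4.2], stated in the notation of §2. There is a Lie homomorphism $\phi\mapsto\Psi$ from $\mathfrak{grt}_1$ to $F(t_0,t_1)$ with
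$$\partial_{t_0}\Psi=\phi(-t_0-t_1,t_0),\qquad\partial_{t_1}\Psi=\phi(-t_0-t_1,t_1).$$
In particular $\Psi$ is symmetric. With $t_{ij}=(t_i,t_j)$, it satisfies
$$\Psi(t_1,t_2)-\Psi(t_0+t_1,t_2)+\Psi(t_0,t_1+t_2)-\Psi(t_0,t_1)=\phi(t_{01},t_{12}),\tag{5}$$
where the right side is evaluated with the bracket (1).

Let $\phi$ have degree $N$ and depth $\ell$, so $1\le\ell<N$. Let $\psi(x,t)$ be the part of $\Psi(x,t)$ of lowest degree in $t$. It has degree $\ell+1$ in $t$ and degree $N-\ell=n-1$ in $x$, and
$$\partial_t\psi(x,t)=\phi_\ell(-x,t).$$

Call the total degree in $t_1,t_2$ the *order*. In (1), the $t_0$-term preserves order, while the $t_1$- and $t_2$-terms lower it by one. So parts of lowest order are bracketed as in $F(x,t_1,t_2)$, where $x=t_0$ is treated as a vector spanning $W$ rather than as a hole. Let $\mathfrak b\subset F(x,t_1,t_2)$ be the subalgebra generated by $(x,t_1)$ and $(t_1,t_2)$.

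**Lemma 6.1.** *The following elements lie in $\mathfrak b$:*
$$\psi(x,t_1+t_2)-\psi(x,t_1)-\psi(x,t_2),\qquad \big(t_1,\partial_x\psi(x,t_2)\big)-\big(t_2,\partial_x\psi(x,t_1)\big).$$

*Proof.* Let $w$ be a nonzero Lie polynomial in two variables, of depth $d$. Then $w(t_{01},t_{12})$ has order at least $d+1$. Its part of order $d+1$ is $w_d((x,t_1),(t_1,t_2))\in\mathfrak b$. This part is nonzero, since its term linear in $t_1$ is $(t_1,w_d(x,t_2))$. So the lowest-order part of any Lie polynomial in $t_{01},t_{12}$ lies in $\mathfrak b$.

The left side of (5) has order at least $\ell+1$. Its part of order $\ell+1$ is the first element of the lemma, because $\Psi(t_1,t_2)$ has order $N+1>\ell+1$.

Now exchange $t_1$ and $t_2$ in (5), and subtract (5). The element $t_{01}+t_{02}+t_{12}$ commutes with each $t_{ij}$, so $\phi(t_{02},t_{12})=\phi(-t_{01}-t_{12},t_{12})$. Using the symmetry of $\Psi$, we find that
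$$\big(\Psi(t_0+t_1,t_2)-\Psi(t_0,t_2)\big)-\big(\Psi(t_0+t_2,t_1)-\Psi(t_0,t_1)\big)$$
is a Lie polynomial in $t_{01},t_{12}$. It has order at least $\ell+2$, and its part of that order is the second element of the lemma. ∎

### 6.2. The construction

Choose mutually orthogonal symplectic pairs $(x,x^*)$, $(a,b)$, $(a',b')$ in $H$. Since $\Theta$ commutes with stabilization, we may enlarge $H$ so that its genus is at least 4. Let $\mu$ and $\mu'$ be the series of §4 for $(a,b)$ and $(a',b')$.

Put $Z=\psi(x,\mu)$, and let $Z_k$ be its part of weight $k+2$. Define
$$u=\partial_bZ_k\in L(x,a,b),\qquad f=(x,u)\in\mathfrak h_g(k).$$
We will prove that
$$\Theta(f)=-n\;x\otimes\phi_\ell(-x,t).\tag{6}$$
A nonzero multiple of $f$ is then the required element $D$.

By Lemma 4.2 and Proposition 3.2, $(t,\mu)=\{(x,\mu),(x^*,t)\}$ lies in $\widehat{\mathfrak p}$. So by Lemma 4.1, the substitution $t_1\mapsto t$, $t_2\mapsto\mu$ sends $\mathfrak b$ into $\widehat{\mathfrak p}$. Lemma 6.1 and (3) now give
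$$(e^{P_a}-1)Z=\psi(x,\mu+t)-\psi(x,\mu)\equiv\psi(x,t),\qquad (t,\partial_xZ)\equiv\big(\mu,\partial_x\psi(x,t)\big).$$

The operator $P_a=\{(a,t),\cdot\}$ preserves $\widehat{\mathfrak p}$ and raises weight by one. Apply $P_a/(e^{P_a}-1)$ to the first congruence. Then take the part of weight $k+3$ in both; this is the weight of $\psi(x,t)$. Since $P_aZ_k=(t,\partial_bZ_k)$, we obtain
$$(t,u)\equiv\psi(x,t),\qquad (t,\partial_xZ_k)\equiv\big(b,\partial_x\psi(x,t)\big).\tag{7}$$

By (2), $(t,u)-\psi(x,t)=p(u)$. Apply (4) with the handle $(a',b')$ and take the part of weight $k+2$. This shows that $(b',u)-Z_k'$ lies in the Johnson image, where $Z'_k$ is $Z_k$ with $a,b$ replaced by $a',b'$. Hence
$$\Theta\big((b',u)\big)=\Theta(Z_k').$$

On the left, the first tensor factor lies in the span of $x,a,b,b'$. On the right, it lies in the span of $x,a',b'$. So only $b'$ and $x$ occur. Compute the coefficient of $b'$ on the left and that of $x$ on the right, using (7), its primed copy, and (2). The result is
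$$\Theta\big((b',u)\big)=-\,b'\otimes\partial_t\psi(x,t)-x\otimes\partial_t\big(b',\partial_x\psi(x,t)\big).$$

The linear map that fixes $x,a,b$ and sends $b'$ to $x$ preserves the form on the span of these four vectors. It therefore commutes with $\Theta$. Applying it, and using $(x,\partial_x\psi)=(n-1)\psi$, gives (6).

For example, in depth one $\psi=\frac12(t,\mathrm{ad}_x^{N-1}t)$ with $N$ odd. The construction gives $f=\frac12(a,\mathrm{ad}_x^Nb)$, which represents Morita's component.

### 6.3. The three assertions

**(1)** Take $x=a_1$. Then $x\otimes\phi_\ell(x,t)$ is a highest weight vector of weight $[n]$ and has degree $\ell$ in $t$. Linearly independent leading terms $\phi_\ell$ give linearly independent vectors. By (6), they all lie in the image of $\bigcap_{j\ne\ell}\ker\Theta_j$ under $\Theta$. Since $\Theta$ is equivariant and kills $\mathfrak m_g(k)$, the multiplicity bound follows.

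**(2)** Let $\varphi:H^{\otimes(k+2)}\to H^{\otimes m}$ be a $j$-fold contraction that kills $\mathfrak m_G(k)$, with $G$ large. Let $\gamma$ be the symplectic map exchanging $(a,b)$ with $(a',b')$ and fixing their orthogonal complement. By (6), $\Theta(\gamma f-f)=0$. Theorem A gives $\gamma f-f\in\mathfrak m_G(k)$, so $\varphi(f)$ is fixed by $\gamma$.

But $\varphi(f)$ involves only $x,a,b$. It must therefore be a multiple of $x^{\otimes m}$. Each monomial of $f$ contains $x$ exactly $n$ times, and $x$ is orthogonal to $x,a,b$. So $\varphi(f)=0$ unless $m=n$, that is, unless $j=\ell$.

**(3)** For each even $M\ge2$ there is an element $\sigma_{M+1}\in\mathfrak{grt}_1$ of depth one with leading term $\mathrm{ad}_x^My$ [D]. The corresponding $\psi$ is $\frac12(t,\mathrm{ad}_x^Mt)$. Suppose $\phi$ has depth $\ell$, with $\psi$ as above. Then $[\phi,\sigma_{M+1}]$ has depth exactly $\ell+1$ provided that
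$$\{\psi,\tfrac12(t,\mathrm{ad}_x^Mt)\}=(v,\mathrm{ad}_x^Mt)\ne0\quad\text{in }F(x,t),\qquad v=[t,\partial_t\psi].$$

The element $v$ is nonzero, of degree $d=\ell+1\ge2$ in $t$. Encode the word $x^{i_0}tx^{i_1}\cdots tx^{i_d}$ as the monomial $s_0^{i_0}\cdots s_d^{i_d}$. Then $v$ becomes a polynomial $q\ne0$. The cyclic word $(v,\mathrm{ad}_x^Mt)$ vanishes if and only if
$$\sum_{c\in\mathbb Z/(d+1)}q(s_c,\dots,s_{c+d})\,(s_{c-1}-s_c)^M=0.$$
Since $d+1\ge3$, the polynomials $(s_{c-1}-s_c)^2$ are distinct and nonzero. By the Vandermonde determinant, the sum cannot vanish for all of $M=2,4,\dots,2d+2$. So depth $\ell+1$ occurs, and induction completes the proof. ∎
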